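# The sharp integrability threshold for stochastic transport with deterministic drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the transport equation on $\mathbb T^d$ with Brownian transport noise, a deterministic divergence-free drift in $L^\infty_tW^{\theta,q}_x$, and densities in $L^\infty_tL^p_x$, $p<\infty$. We show that the threshold for uniqueness of nonnegative solutions adapted to the noise is
$$(1+\theta)q=\min\Big\{d,\ \frac{2dp}{dp-d+1}\Big\}.$$
Below it we construct global-in-time solutions with the same datum that differ almost surely. This strictly enlarges the range of Modena and Schenke, whose solutions exist only up to a stopping time. Above it we prove uniqueness, also for drifts that violate the Ladyzhenskaya–Prodi–Serrin condition. The same threshold holds for the advection–diffusion equation.

## 1. Introduction

Let $d\ge2$, let $B$ be a standard Brownian motion in $\mathbb R^d$, and let $u$ be a deterministic divergence-free field on $[0,1]\times\mathbb T^d$. We study
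$$d\rho+\operatorname{div}(u\rho)\,dt+\nabla\rho\circ dB=0\tag{STE}$$
and the equation solved by its mean,
$$\partial_t\rho+\operatorname{div}(u\rho)=\tfrac12\Delta\rho.\tag{ADE}$$
Throughout, $\theta\in[0,1]$, $q\in(1,\infty)$, $W^{\theta,q}$ is the Bessel potential space, and
$$\gamma:=(1+\theta)q .$$

An *$L^p$-solution of (STE)* with datum $\rho_0\in L^p(\mathbb T^d)$ is a process $\rho\in L^\infty_{\omega,t}L^p_x$ with $\rho u\in L^\infty_{\omega,t}L^1_x$. It is progressively measurable for the augmented filtration $(\mathcal F_t)$ of $B$, continuous in time as a distribution, and satisfies, for every smooth $\varphi$, almost surely for all $t\in[0,1]$,
$$\langle\rho(t),\varphi\rangle=\langle\rho_0,\varphi\rangle+\int_0^t\Big(\langle\rho u,\nabla\varphi\rangle+\tfrac12\langle\rho,\Delta\varphi\rangle\Big)ds+\int_0^t\langle\rho,\nabla\varphi\rangle\cdot dB.\tag{1}$$
This is [MS, Definition 1.2] with the Brownian filtration and no stopping time. An *$L^p$-solution of (ADE)* is a distributional solution $\rho\in L^\infty_tL^p_x$ of the Cauchy problem with $\rho u\in L^1_{t,x}$.

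### Previous results

**Stochastic transport.** Noise restores uniqueness for Hölder drifts [FGP] and under the Ladyzhenskaya–Prodi–Serrin (LPS) condition [BFGM]. After Sobolev embedding, the strict LPS condition reads $\gamma>d$. Modena and Schenke [MS] proved nonuniqueness with a deterministic $u\in C_tW^{\theta,q}$ when
$$\gamma<d,\qquad \frac1p+\frac1q>1+\frac\theta d.\tag{2}$$
Their solutions exist only up to a stopping time. They left open global existence and the remaining exponents. To my knowledge, theirs is the best previous nonuniqueness result in these classes. The drifts in [KY] are random.

**Transport without noise.** For $\theta=1$ the threshold is $\frac{d-1}{dp}+\frac1q=1$. Uniqueness of nonnegative solutions is due to Bruè, Colombo and De Lellis [BCD], and sharpness to Bruè, Colombo and Kumar [BCK]. R. Colombo and Sorella [CS] and Huysmans [H] recently extended uniqueness to signed solutions.

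**Advection–diffusion.** For $\theta=0$, Bonicatto, Ciampa and Crippa [BCC] proved uniqueness when $\frac1p+\frac1q\le\frac12$, and asked about the regime $\frac12<\frac1p+\frac1q\le1$. Modena and Sattig [MSa] obtained nonuniqueness by convex integration. Lü and Röckner [LR] and Lü [L] obtained nonunique probability densities for $u\in C_tL^q$, $q<d$; in [L] the densities reach $C_tL^{q'}$. Moerschell and Sorella [MoS] constructed nonunique bounded solutions on $\mathbb T^2$ for $\theta=0$, $q<2$. These examples do not by themselves give solutions of (STE).

### Results

For $1\le p<\infty$ put
$$\gamma_*:=\min\Big\{d,\ \frac{2dp}{dp-d+1}\Big\}.$$
Thus $\gamma<\gamma_*$ means that $\gamma<d$ and $\frac{d-1}{dp}+\frac2\gamma>1$.

**Theorem 1 (nonuniqueness).** *Let $1\le p<\infty$, $\gamma<\gamma_*$ and $\mathfrak p<1$. There are $\bar p\in(p,\infty)$, a deterministic divergence-free $u\in C([0,1];W^{\theta,q}\cap L^{\bar p'})$, and a nonnegative $L^{\bar p}$-solution $\rho$ of (STE) on all of $[0,1]$, with $\rho_0=1$, such that:*

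1. *Almost surely, $\rho$ differs from the constant solution $1$ at arbitrarily small times.*
2. *There is a stopping time $\mathfrak t\in(0,1]$ with $\mathbb P(\mathfrak t=1)>\mathfrak p$ such that, almost surely, $\rho\in C([0,\mathfrak t];L^{\bar p})$ and $\rho u\in C([0,\mathfrak t];L^1)$.*
3. *$\mathbb E\rho$ is a nonconstant, nonnegative $L^{\bar p}$-solution of (ADE) with datum $1$.*

**Theorem 2 (uniqueness).** *Let $1\le p\le\infty$ and let $u\in L^\infty([0,1];W^{\theta,q})$ be divergence-free. For each datum, each of (STE) and (ADE) has*

1. *at most one $L^p$-solution if $\gamma>d$;*
2. *at most one nonnegative $L^p$-solution if $\frac{d-1}{dp}+\frac2\gamma<1$;*
3. *at most one $L^p$-solution if $\frac1p+\frac2\gamma<1$.*

*In particular, nonnegative solutions are unique whenever $\gamma>\gamma_*$.*

The pair $0$, $\rho-1$ has all the properties asserted in the main theorem of [MS], and it is global in time. The range is strictly larger. Indeed, under (2),
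$$\frac{d-1}{dp}+\frac2\gamma>\frac{d-1}{d}\Big(1+\frac\theta d-\frac1q\Big)+\frac{2}{(1+\theta)q}>1+\frac1{d^2},$$
because the middle expression increases with $1/q$ and equals $1+d^{-2}$ at $1/q=(1+\theta)/d$.

For example, take $d=3$ and $u\in L^\infty_tL^{5/2}$. Then (2) requires $p<5/3$, whereas the threshold is $p=10/3$. If $\gamma<2$, uniqueness fails for every finite $p$. On the other hand, for $d\ge3$, Theorem 2 gives uniqueness in part of the region where [MS, Figure 1] expected nonuniqueness. Part 1 of Theorem 2 is a routine argument, included to cover all $p\ge1$.

The threshold $\gamma_*$ is also sharp for signed solutions in two cases. The first is $p(d-2)\le d-1$, which includes every $p$ when $d=2$; there $\gamma_*=d$. The second is $\theta=1$, by [H, Theorem 1.1] applied pathwise to $u(t,x+B_t)$.

I do not treat the borderline $\gamma=\gamma_*$, nonuniqueness for $p=\infty$, or signed solutions with $\theta<1$ and $\gamma_*<\gamma\le\min\{d,2p'\}$. Uniqueness for (STE) is proved among solutions adapted to $B$, as in the definition above.

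### Method and credit

Theorem 1 does not use convex integration. From [BCK] I take two ideas: defining the drift as a fixed point containing rescaled copies of itself, and moving mass asynchronously. The new point is that one drift can perform *every* bounded rearrangement of mass in a cube, for *every* small Hölder perturbation, without anticipating the perturbation. Small copies of this drift can therefore correct the random displacement caused by the noise, although their positions are deterministic. The transposition in Lemma 5 is the multistage routing trick familiar from switching networks (Clos, Valiant).

Theorem 2 uses the reduction to (ADE) by Wiener chaos or exponential martingales [M, FNO], and the commutator of [DL]. The new ingredient is a bootstrap for a weighted Fisher information. The estimate for the Sobolev part of the drift parallels the weighted estimates in [BCD, H].

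## 2. A drift that performs every rearrangement

In Sections 2 and 3 we assume $\gamma<\gamma_*$, and $|\cdot|$ is the maximum norm on $\mathbb R^d$. Write $Q(z,r)=z+[-r,r)^d$ and $Q_r=Q(0,r)$.

### 2.1 Exponents and statement

**Lemma 3.** *There are $k>0$, $\beta>2$, $\alpha\in(0,\frac12)$, $\bar p\in(p,\infty)$ and $\bar\theta$, with $\bar\theta=1$ if $\theta=1$ and $\theta<\bar\theta<1$ otherwise, such that $\nu:=\min\{\beta,d\}+dk$ satisfies*
$$\alpha(\beta+k)>1+k,\qquad \nu>\bar p\,dk,\qquad \nu>\bar p'(\beta-1),\qquad \nu>q\big(\beta-1+\bar\theta(1+k)\big).\tag{3}$$

*Proof.* First set $\beta=k+2$. We claim that $k$ can be chosen so that
$$\nu>\gamma(1+k),\qquad \nu>p\,dk,\qquad \nu>1+(d+1)k.$$
If $d=2$, then $\gamma<2$ and any small $k$ works. If $d\ge3$ and $0<k<d-2$, then $\nu=2+(d+1)k$, and $\Gamma:=\nu/(1+k)$ takes every value in $(2,d)$. Choose $k$ with $\Gamma>\gamma$ and $\frac{d-1}{dp}+\frac2\Gamma>1$. Since $1-\frac2\Gamma=\frac{(d-1)k}\nu$, the last condition says $\nu>p\,dk$. This proves the claim.

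Now choose $\bar p$ with $\frac{dk}\nu<\frac1{\bar p}<\min\{\frac1p,1-\frac{1+k}\nu\}$. The last three inequalities of (3) hold with $\bar\theta=\theta$. They persist when $\beta$, and $\bar\theta$ if $\theta<1$, are slightly increased. Then $\beta+k>2(1+k)$, so the first inequality holds for $\alpha$ close to $\frac12$. ∎

Let $X$ be the Banach space of vector fields on $\mathbb R^d$ that vanish outside $Q_{3/2}$ and have finite norm
$$\|v\|_X=\|v\|_{\bar p'}+[v],\qquad [v]=\sup_{y\ne0}|y|^{-\bar\theta}\|v(\cdot+y)-v\|_q .$$
Taking $y$ large gives $\|v\|_q\le C[v]$. Hence $X$ embeds in $W^{\theta,q}$: by difference quotients if $\theta=1$, and by $B^{\bar\theta}_{q,\infty}\subset W^{\theta,q}$ otherwise.

A *task* is a pair $(f,g)$ of measurable functions with
$$0\le f,g\le \mathbf 1_{Q_2},\qquad f=g\ \text{ outside }Q_1,\qquad \textstyle\int f=\int g .$$
Let $\mathcal W_\eta$ be the set of paths $w:[0,1]\to\mathbb R^d$ with $w(0)=0$ and $|w(t)-w(s)|\le\eta|t-s|^\alpha$. Tasks carry the $L^1$ topology and paths the uniform topology. Put $v^w(t,x)=v(t,x+w(t))$.

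**Proposition 4.** *There are $\eta,C>0$, a divergence-free $v\in C(\mathbb R;X)$ vanishing for $t\notin[0,1]$, and a continuous map $(f,g,w)\mapsto S\in C_b(\mathbb R;L^{\bar p})$, defined for all tasks and all $w\in\mathcal W_\eta$, such that:*

- (a) *$S\ge0$, $S=0$ outside $Q_2$, $\|S(t)\|_{\bar p}\le C$, $S=f$ for $t\le0$, and $S=g$ for $t\ge1$.*
- (b) *$S(t)$ depends on $w$ only through $w|_{[0,t]}$.*
- (c) *$\partial_tS+\operatorname{div}(Sv^w)=0$ on $\mathbb R\times\mathbb R^d$.*
- (d) *Along a fixed sequence $t_m\downarrow0$, $S(t_m)$ vanishes on a subset of $Q_2$ of positive measure.*

We first reduce any task to countably many smaller tasks, placed in deterministic space-time boxes. We then iterate this reduction.

### 2.2 Scales

Let $N>2^d$ be a large even integer. Set
$$K=20^d,\qquad D=(2N)^d,\qquad G=\lceil N^\beta\rceil,\qquad P=\lceil D/G\rceil,$$
and, for $j\ge1$,
$$\ell_j=N^{-j},\qquad r_j=\ell_j^{1+k},\qquad R_j=4r_{j-1},$$
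$$\tau_j=(3\cdot5^dG)^{-j},\qquad H_j=\frac{\tau_{j+1}}{\lceil6\ell_j/r_j\rceil},\qquad h_j=\frac{H_j}D,$$
$$A_j=K(1+D\ell_{j+1}^{-dk}),\qquad U_j=R_j/h_j,\qquad V_j=P^jR_j^d .$$
The last three numbers are the density, speed and occupied volume at level $j$. With $C$ independent of $N$,
$$A_j\le C_N\ell_j^{-dk},\qquad U_j\le C_NC^j\ell_j^{1-\beta},\qquad V_j\le C_NC^j\ell_j^{\nu}.$$
By (3), we can fix $N$ so large that $P<N^d$ and
$$\varepsilon_j:=A_jV_j^{1/\bar p}+U_jV_j^{1/\bar p'}+2U_jR_j^{-\bar\theta}V_j^{1/q}$$
decays geometrically. Also $\tau_j\le\ell_j^\beta$ and $H_j\le\ell_j^{\beta+k}$, and (3) implies $\alpha\beta>1$. We can therefore fix $J\ge3$ such that
$$\sum_{j\ge J}\varepsilon_j\le\tfrac12,\qquad\text{and}\qquad 3R_j\le\ell_j,\quad \tau_j^\alpha\le\ell_{j+1},\quad H_j^\alpha\le r_j\quad(j\ge J).\tag{4}$$
Finally, set $\eta=\ell_J^2/20$.

### 2.3 The schedule

Nothing in this subsection depends on $(f,g,w)$.

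A *node* $e$ of level $j\ge J$ consists of a time interval $I_e=[s_e,s_e+\tau_j)$, during which it is *active*, and a centre $z_e$. Its *workspace* is $Q(z_e,5\ell_j)$. Its *port* is the point $\pi_e=z_e+(4\ell_j,0,\dots,0)$.

**Roots.** Tile $Q_1$ by $n_0=N^{dJ}$ cells $C_a=Q(z_a,\ell_J)$. Colour the cells by their grid coordinates modulo $5$. Split each of the $5^d$ colour classes into at most $G^J$ nonempty groups of at most $P^J$ cells; this is possible because $PG\ge N^d$.

A *round* treats the groups one after another, each for a time $2\tau_J$. During that time, each cell $C_a$ of the group receives two consecutive nodes of level $J$ with centre $z_a$. These nodes are the *roots*. A round lasts at most $2\cdot5^dG^J\tau_J\le2\cdot3^{-J}<\frac15$. We schedule three rounds, starting at times $0$, $\frac25$ and $\frac45$.

**Children.** Let $e$ have level $j$. Tile $Q(z_e,2\ell_j)$ by $D$ cubes $Q(z_{e'},\ell_{j+1})$. Their centres are the centres of the $D$ children $e'$ of $e$, which have level $j+1$. Colour the tiles modulo $5$, and split each colour class into $G$ possibly empty *batches* of at most $P$ tiles.

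Divide $I_e$ into $5^dG$ consecutive triples of intervals of length $\tau_{j+1}$, one triple for each batch. For a child $e'$, let $I_{e'}$ be the middle interval of its batch's triple.

The *route* $\zeta_{e'}:\overline{I_e}\to\mathbb R^d$ equals $\pi_e$ outside this triple. It moves at constant velocity to $\pi_{e'}$ during the first interval, stays there during $I_{e'}$, and moves back at constant velocity during the third. Note that $|\pi_e-\pi_{e'}|\le6\ell_j$ and $|\zeta_{e'}-z_e|\le4\ell_j$.

**Calls.** Divide $I_e$ into *ticks* of length $H_j$. A route moves by at most $r_j$ in one tick. Divide each tick $[t_0,t_0+H_j)$ into $D$ slots of length $h_j$, one for each child.

If the child $e'$ is not active during the tick, its slot defines a *call* $c$ of level $j$. The call has time interval $I_c=[t_c,t_c+h_j)$ equal to the slot, and centre $z_c=\zeta_{e'}(t_0)$. For $t$ in the tick, let $O_e(t)$ be the union of the cubes $Q(z_c,3R_j)$ over all calls of $e$ in that tick.

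**Separation.** The workspaces of the children of $e$ lie in $Q(z_e,3\ell_j)$, and all workspaces lie in $Q_{3/2}$. By the colouring and induction, at most $P^j$ nodes of level $j$ are active at any time, and their workspaces are disjoint.

By (4), $O_e(t)$ lies in the workspace of $e$. If a child of $e$ is active at time $t$, all calls of the current tick are centred at $\pi_e$. Then $O_e(t)\subset Q(\pi_e,\ell_j)$, which is disjoint from $Q(z_e,3\ell_j)$. Consequently:

> **(Sep)** If $e\ne\tilde e$ are active at time $t$, and the level of $\tilde e$ is at least that of $e$, then $O_e(t)$ is disjoint from the workspace of $\tilde e$. In particular, the sets $O_e(t)$ are pairwise disjoint.

Each node makes at most one call at a time. So the boxes $I_c\times Q(z_c,3R_j)$ are pairwise disjoint, and at most $P^j$ calls of level $j$ run at any time. There are at most $P^j/h_j$ calls of level $j$ in total. Below, $j$ always denotes the level of the call $c$. We obtain
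$$\sum_cA_jR_j^{d+1}\le\sum_{j\ge J}A_jU_jV_j\le\sum_{j\ge J}\varepsilon_j^2\le\tfrac14.\tag{5}$$

### 2.4 Reduction to smaller tasks

For $w\in\mathcal W_\eta$ and a call $c$, define
$$y_c=z_c-w(t_c),\qquad Z_c=I_c\times Q(y_c,2R_j),$$
$$\mathcal T_cF(t,x)=A_jF\Big(\frac{t-t_c}{h_j},\frac{x-y_c}{R_j}\Big),\qquad w_c(s)=\frac{w(t_c+h_js)-w(t_c)}{R_j}.$$
Since $h_j^\alpha\le r_j<R_j$, we have $w_c\in\mathcal W_\eta$. Moreover, $x+w(t)\in Q(z_c,3R_j)$ for $(t,x)\in Z_c$. Hence the sets $Z_c$ are pairwise disjoint subsets of $[0,1]\times Q_2$.

Let $L(f,g)(t)=(1-t)f+tg$ on $[0,1]$, extended by $f$ for $t\le0$ and by $g$ for $t\ge1$. For a space-time distribution $\mathcal R$, let $\|\mathcal R\|_*$ be the supremum of $|\langle\mathcal R,\varphi\rangle|$ over test functions that are $1$-Lipschitz in $x$. Then
$$\|\partial_tL(f,g)\|_*\le2^d,\qquad \|h_j^{-1}\mathcal T_c\mathcal R\|_*=A_jR_j^{d+1}\|\mathcal R\|_*.\tag{6}$$

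**Lemma 5.** *There is a smooth divergence-free field $v_*$, compactly supported in $\big((\frac15,\frac25)\cup(\frac35,\frac45)\big)\times Q_1$, with the following property. For every $(f,g,w)$ there are $\sigma\in C_b(\mathbb R;L^{\bar p})$ and tasks $(f_c,g_c)$, each depending continuously on $(f,g,w)$, such that:*

- (i) *$\sigma$ satisfies (a) and (b), and $\sigma(\frac15)$ vanishes on a subset of $Q_1$ of positive measure.*
- (ii) *$\sigma=\mathcal T_cL(f_c,g_c)$ on $Z_c$, and $(f_c,g_c)$ depends on $w$ only through $w|_{[0,t_c]}$.*
- (iii) *$\partial_t\sigma+\operatorname{div}(\sigma v_*^w)=\sum_ch_j^{-1}\mathcal T_c\,\partial_tL(f_c,g_c)$.*

The series in (iii) converges by (5) and (6).

*Proof.* **Step 1: the field $v_*$.** Subdivide each cell $C_a$ into $n_0$ cubes $Q(z_{ab},20\eta)$, $1\le b\le n_0$. Let $\xi_{ab}$ be the indicator of $Q(z_{ab},\eta)$, normalised to have integral one.

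We exchange the positions $z_{ab}$ and $z_{ba}$ for all $a<b$, moving one small cube at a time. The origin serves as a temporary parking place; it is a vertex of the fine grid because $N$ is even. Each move follows a smooth curve $\zeta(t)$, constant near its endpoints, that stays at distance greater than $5\eta$ from $\partial Q_1$ and from the centres of the resting cubes. Such curves exist because, for $d\ge2$, an open cube remains connected when finitely many disjoint closed cubes are removed from its interior.

Let $\vartheta$ be a smooth cutoff equal to $1$ near $\{|x|\le2\eta\}$ and supported in $\{|x|<3\eta\}$. For $y\in\mathbb R^d$, the field
$$W_i(y,x)=\frac1{d-1}\sum_l\partial_{x_l}\big[\vartheta(x)(y_ix_l-y_lx_i)\big]$$
is divergence-free and equals $y$ for $|x|\le2\eta$. During a move, put $v_*(t,x)=W(\dot\zeta(t),x-\zeta(t))$.

Since $|w|\le\eta$, the field $v_*^w$ equals $\dot\zeta$ on the moving cube. It vanishes on the resting cubes and outside $Q_1$. Thus, for every $w\in\mathcal W_\eta$, it transports each $\xi_{ab}$ rigidly to $\xi_{ba}$. We perform this transposition once in $(\frac15,\frac25)$ and once in $(\frac35,\frac45)$.

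Let $m_a=n_0^{-1}\int_{C_a}f$ and $m_a'=n_0^{-1}\int_{C_a}g$. At the times $0,\frac15,\dots,1$, the density $\sigma$ will equal $f$ outside $Q_1$. Inside $Q_1$ it will be, successively,
$$f,\qquad \sum_{a,b}m_a\xi_{ab},\qquad \sum_{a,b}m_a\xi_{ba},\qquad \sum_{a,b}m'_a\xi_{ba},\qquad \sum_{a,b}m'_a\xi_{ab},\qquad g .$$
All six functions take values in $[0,K]$, and the second vanishes on most of $Q_1$. The second and fourth transitions are made by $v_*^w$. The other three preserve the mass of every cell; for the middle one, use $\sum m_a=\sum m_a'$.

It remains to use one round to change $F$ into $F'$, where $0\le F,F'\le K$, $F=F'$ outside $Q_1$, and $\int_{C_a}F=\int_{C_a}F'$ for all $a$.

**Step 2: rules for the nodes.** Let $\chi_i$ be the normalised indicator of $Q_{r_i}$. An *$i$-packet at $(t,z)$* is a function $m\chi_i(\cdot-y)$ with $m\ge0$ and $|y+w(t)-z|\le r_i$.

At time $s_e$, a node $e$ of level $j$ is given:

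- two functions $\phi,\psi$ with values in $[0,K]$;
- a box $E_e$ of measure at most $(2\ell_j)^d$, with $E_e+w(s_e)\subset Q(z_e,2\ell_j)$;
- an *incoming* $(j-1)$-packet or $j$-packet at $(s_e,\pi_e)$, of mass $\int_{E_e}\psi$.

Its job is to replace $\phi$ by $\psi$ on $E_e$, and to return the *outgoing packet*
$$\Big(\int_{E_e}\phi\Big)\,\chi_j\big(\cdot-\pi_e+w(s_e+\tau_j-H_j)\big).\tag{7}$$
By (4), this is a $j$-packet at $(s_e+\tau_j,\pi_e)$.

Both roots of a cell have $E_e=C_a$. The first has $(\phi,\psi)=(F,0)$ and incoming packet zero. The second has $(\phi,\psi)=(0,F')$ and receives the outgoing packet of the first. Each node follows three rules.

1. At time $s_e$, partition $E_e$ into the boxes $E_{e'}=E_e\cap\big(Q(z_{e'},\ell_{j+1})-w(s_e)\big)$. Split the incoming packet into multiples of itself, one for each child $e'$, with masses $\int_{E_{e'}}\psi$.
2. Consider the call belonging to a child $e'$ and a tick $[t_0,t_0+H_j)$. During this call, change the packet of $e'$, linearly in time and keeping its mass $m$, into $m\chi_j(\cdot-\zeta_{e'}(t_0+H_j)+w(t_0))$. For the rest of the tick, leave this packet unchanged.
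3. At time $s_{e'}$, hand the packet of $e'$ to $e'$ as its incoming packet, together with $E_{e'},\phi,\psi$. At the end of $I_{e'}$, take back the outgoing packet of $e'$ in its place.

These rules are consistent. The bound $\tau_j^\alpha\le\ell_{j+1}$ gives $E_{e'}+w(s_{e'})\subset Q(z_{e'},2\ell_{j+1})$. The bound $H_j^\alpha\le r_j$ shows that rule 2 produces a $j$-packet at $(t_0+H_j,\zeta_{e'}(t_0+H_j))$. No child is active during the last tick, so at its end the $D$ packets add up to (7).

In rule 2, the old packet is an $i$-packet at $(t_0,z_c)$ with $|i-j|\le1$. Hence every $x$ in the support of the old or the new packet satisfies
$$|x+w(t)-z_c|\le2r_{j-1}+r_j<R_j\qquad\text{throughout the tick.}\tag{8}$$
Each packet has mass at most $K(2\ell_{j+1})^d$, and thus height at most $K\ell_{j+1}^{-dk}$. So the packets held by $e$ at time $t$ are supported in $O_e(t)-w(t)$, and their sum is at most $A_j-K$.

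**Step 3: truncation.** Fix $n>J$. Let $\sigma^n$ be the sum of a *background*, initially $F$, and all packets currently held by nodes. Nodes of level less than $n$ follow the rules. A node $e$ of level $n$ ignores its children. Instead, linearly in time during $I_e$, it changes the background on $E_e$ from $\phi$ to $\psi$, and changes its incoming packet into its outgoing packet. This preserves mass. By (4), at time $t$ it affects only points $x$ for which $x+w(t)$ is in the workspace of $e$.

For each root, the boxes of its descendants of level $n$ partition its cell. Hence $\sigma^n$ is a nonnegative continuous path in $L^{\bar p}$ from $F$ to $F'$. It is supported in $Q_2$, and its background takes values in $[0,K]$. We keep it constant between the end of the round and the next multiple of $\frac15$.

The packets held at level $j\le n$ sum to at most $A_j$, on a set of measure at most $C_NV_j$. Their $L^{\bar p}$ norm is therefore at most $C_N\varepsilon_j$. For $n'>n$, the backgrounds of $\sigma^{n'}$ and $\sigma^n$ differ only on the boxes of the active nodes of level $n$. Thus
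$$\sup_t\|\sigma^{n'}(t)-\sigma^n(t)\|_{\bar p}\le K\big(P^n(2\ell_n)^d\big)^{1/\bar p}+C_N\sum_{j\ge n}\varepsilon_j\longrightarrow0,$$
uniformly in $(f,g,w)$. Let $\sigma$ be the limit. It satisfies (a).

Each $\sigma^n$ is built from finitely many translations, restrictions to boxes and integrals. It therefore depends continuously on $(f,g,w)$, and so does $\sigma$. The only terms of $\sigma^n(t)$ that use future values of $w$ are the outgoing packets of the active nodes of level $n$. These tend to zero, so $\sigma$ satisfies (b).

**Step 4: proof of (ii) and (iii).** Let $c$ be a call of a node $e$ of level $j<n$. By (Sep), the packets of other nodes and the changes of background do not meet $Z_c$. For the same reason, $\sigma^n|_{Z_c}$ does not depend on $n>j$. The other packets of $e$ are constant during $I_c$.

So on $Z_c$, the function $\sigma$ interpolates linearly between two functions with values in $[0,A_j]$. They have the same integral, and by (8) they agree outside $Q(y_c,R_j)$. After rescaling they form a task $(f_c,g_c)$. This task is determined at time $t_c$ and depends continuously on $(f,g,w)$. This proves (ii).

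During a round, $\partial_t\sigma^n$ is the sum of the terms in (iii) of level less than $n$, plus one term for each node of level $n$. Each of the latter has zero spatial mean, space-time $L^1$ norm at most $C\ell_n^d$, and spatial support of diameter at most $10\ell_n$. There are at most $6D^n$ such nodes. Their total $\|\cdot\|_*$ norm is at most
$$CD^n\ell_n^{d+1}=C(2^d/N)^n\to0 .$$
This proves (iii). ∎

### 2.5 Proof of Proposition 4

Set $v_0=0$ and $S_0=L$, and define
$$v_{m+1}(t,x)=v_*(t,x)+\sum_cU_j\,v_m\Big(\frac{t-t_c}{h_j},\frac{x-z_c}{R_j}\Big),$$
$$S_{m+1}(f,g,w)=\sigma+\sum_c\mathcal T_c\big[S_m(f_c,g_c,w_c)-L(f_c,g_c)\big].$$
The fields $v_m$ do not depend on $(f,g,w)$. Inductively, $v_m$ and $S_m-L$ are continuous in time, and vanish outside $[0,1]\times Q_{3/2}$ and $[0,1]\times Q_2$ respectively.

Each level contributes finitely many terms. At any time at most $P^j$ terms of level $j$ are nonzero, and they have disjoint supports. So the level-$j$ part of the first sum has $L^{\bar p'}$ norm at most $U_jV_j^{1/\bar p'}\sup_t\|v_m\|_{\bar p'}$, and seminorm at most $2U_jR_j^{-\bar\theta}V_j^{1/q}\sup_t[v_m]$. For the seminorm, note that at most two terms contribute to a difference between $x+y$ and $x$. Similarly, the level-$j$ part of the second sum has $L^{\bar p}$ norm at most $A_jV_j^{1/\bar p}\sup\|S_m-L\|_{\bar p}$.

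The same bounds hold for differences of iterates. By (4), both iterations contract by a factor $\frac12$. Hence $v_m\to v$ in $C_b(\mathbb R;X)$, and $S_m\to S$ in $L^{\bar p}$ uniformly in $(t,f,g,w)$. The field $v$ is divergence-free.

By (ii), $S_{m+1}$ equals $\mathcal T_cS_m(f_c,g_c,w_c)$ on $Z_c$, and equals $\sigma$ outside $\bigcup_cZ_c$. Thus (a), (b) and continuity in $(f,g,w)$ pass by induction to $S_m$, and then to $S$.

To prove (c), let $\mathcal R_m=\partial_tS_m+\operatorname{div}(S_mv_m^w)$. The term of $v_{m+1}^w$ belonging to $c$ is $U_jA_j^{-1}\mathcal T_c(v_m^{w_c})$, which vanishes outside $Z_c$. Also $v_*$ vanishes during every call. Hence
$$S_{m+1}v_{m+1}^w=\sigma v_*^w+\sum_cU_j\,\mathcal T_c\big[S_m(f_c,g_c,w_c)\,v_m^{w_c}\big].$$
Together with (iii), this gives
$$\mathcal R_{m+1}(f,g,w)=\sum_ch_j^{-1}\mathcal T_c\mathcal R_m(f_c,g_c,w_c).$$
By (5) and (6), $\|\mathcal R_m\|_*\le2^d4^{-m}$. By Hölder's inequality, $S_mv_m^w\to Sv^w$ in $L^1$. This proves (c).

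No call runs at time $\frac15$, so $S(\frac15)=\sigma(\frac15)$ vanishes on a subset of $Q_1$ of positive measure. There is a call of level $J$ with $t_c=0$, and $S=\mathcal T_cS(f_c,g_c,w_c)$ on its box $Z_c$. Induction gives (d) with $t_m=h_J^m/5$. ∎

## 3. Proof of Theorem 1

Identify $\mathbb T^d$ with $Q_{1/2}$. For a small $T\in(0,1)$ put
$$u(t,x)=(5T)^{-1}v(t/T,5x).$$
This field is deterministic, divergence-free, and in $C_t(W^{\theta,q}\cap L^{\bar p'})$.

**Up to a stopping time.** The Hölder seminorm $[B]_{\alpha;[0,t]}$ is adapted. It is continuous in $t$ and vanishes at $t=0$, because $B$ is Hölder continuous with an exponent larger than $\alpha$. Let $\mathfrak t$ be the first $t\le T$ at which it reaches $\eta/(5T^\alpha)$, and let $\mathfrak t=1$ if there is no such $t$. Then $\mathfrak t>0$ almost surely. By Brownian scaling,
$$\mathbb P(\mathfrak t<1)=\mathbb P\Big([B]_{\alpha;[0,1]}\ge\frac{\eta}{5\sqrt T}\Big)\to0\qquad(T\to0).$$
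The path $w(s)=5B_{(Ts)\wedge\mathfrak t}$ belongs to $\mathcal W_\eta$. Fix a task with $f=\frac12\mathbf 1_{Q_2}$ and $g\ne f$. Let $S=S(f,g,w)$ and
$$\tilde\rho(t,x)=1+2\big(S(t/T,5x)-f(5x)\big).$$
By Proposition 4, $\tilde\rho$ is nonnegative, adapted and continuous in $L^{\bar p}$. It starts from $1$, and its norm is bounded by a deterministic constant $C$ independent of $T$. Since $f$ is constant on the support of $v^w$,
$$\partial_t\tilde\rho+\operatorname{div}(\tilde\rho\,u^B)=0\tag{9}$$
on $[0,\mathfrak t]$, where $u^B(t,x)=u(t,x+B_t)$.

**Continuation.** Let $u_n$ be smooth spatial mollifications of $u$, so that $u_n\to u$ in $C_tL^{\bar p'}$. Let $\tilde\rho_n=\tilde\rho$ on $[0,\mathfrak t]$. After time $\mathfrak t$, define $\tilde\rho_n$ by transporting $\tilde\rho(\mathfrak t)$ with the volume-preserving flow of $u_n^B$. These processes are adapted, continuous and nonnegative, with $\|\tilde\rho_n(t)\|_{\bar p}\le C$. For smooth $\varphi$,
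$$\langle\tilde\rho_n(t),\varphi\rangle=\langle1,\varphi\rangle+\int_0^t\langle\tilde\rho_nu^B,\nabla\varphi\rangle\,ds+o(1)$$
uniformly in $(\omega,t)$.

Take a weak limit point in $L^{\bar p}(\Omega\times[0,1]\times\mathbb T^d)$. Progressive measurability, nonnegativity and the norm bound define a closed convex set, so the limit retains them. The limit satisfies the identity without the error term for almost every $(\omega,t)$. The right-hand side, for a countable dense set of $\varphi$, then defines an adapted version that is weakly continuous in $L^{\bar p}$.

This version solves (9) on $[0,1]$ and agrees with $\tilde\rho$ on $[0,\mathfrak t]$. We call it $\tilde\rho$ from now on.

**Return to (STE).** Put $\rho(t,x)=\tilde\rho(t,x-B_t)$. Hölder's inequality gives $\rho u\in L^\infty_{\omega,t}L^1_x$. For a Fourier mode $\varphi$,
$$\langle\rho(t),\varphi\rangle=\varphi(B_t)\langle\tilde\rho(t),\varphi\rangle .$$
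Itô's product rule and (9) give (1) for such $\varphi$. Summing Fourier series gives (1) for all smooth $\varphi$.

Assertion 2 holds for small $T$. By (d), $\rho(Tt_m)$ vanishes on a set of positive measure whenever $Tt_m\le\mathfrak t$, which proves assertion 1. Taking expectations in (1) shows that $\mathbb E\rho$ solves (ADE). On $\{\mathfrak t=1\}$, $\rho(T)$ is the translate by $B_T$ of $1+2(g-f)(5\,\cdot)$. Since $C$ does not depend on $T$,
$$\mathbb E\rho(T)\to1+2(g-f)(5\,\cdot)\quad\text{in }L^{\bar p}\text{ as }T\to0 .$$
The limit is not constant, so assertion 3 holds for small $T$. ∎

## 4. Proof of Theorem 2

The auxiliary notation of this section is independent of Sections 2 and 3.

### 4.1 Reductions

**From (STE) to (ADE).** Let $h:[0,1]\to\mathbb R^d$ be a deterministic step function, and let
$$M_t=\exp\Big(\int_0^th\cdot dB-\tfrac12\int_0^t|h|^2ds\Big).$$
If $\rho$ is an $L^p$-solution of (STE), Itô's product rule shows that $\mathbb E[M_t\rho(t)]$ is an $L^p$-solution of (ADE) with drift $u+h$ and the same datum. It is nonnegative if $\rho$ is. The drift $u+h$ satisfies the same hypotheses as $u$. As $h$ varies, the variables $M_t$ span a dense subspace of $L^2(\mathcal F_t)$. So it suffices to treat (ADE).

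**Proof of part 1.** If $\gamma>d$, then $u\in L^\infty_tL^r$ for some $r\in(d,\infty)$. Let $\rho$ be the difference of two solutions. Duhamel's formula and the heat kernel bounds give
$$\|u\rho(t)\|_1\le C\|\rho(t)\|_{r'}\le C\int_0^t(t-s)^{-\frac12-\frac d{2r}}\|u\rho(s)\|_1\,ds .$$
The kernel is integrable. Integrating over successive short time intervals gives $u\rho=0$, and hence $\rho=0$.

**Splitting the drift.** In parts 2 and 3 we may now assume $2<\gamma\le d$ and $p<\infty$. Since $\frac1q=\frac{1-\theta}\gamma+\frac{2\theta}\gamma$, complex interpolation gives
$$W^{\theta,q}=[L^\gamma,W^{1,\gamma/2}]_\theta\subset L^\gamma+W^{1,\gamma/2}.$$
See [BL, Theorem 6.4.5]; the periodic case follows by localisation, and the inclusion is trivial for $\theta\in\{0,1\}$. The Leray projection is bounded on both summands. Hence every divergence-free $u\in W^{\theta,q}$ can be written as
$$u=a+b,\qquad \operatorname{div}a=\operatorname{div}b=0,\qquad \|a\|_\gamma+\|b\|_{W^{1,\gamma/2}}\le C\|u\|_{W^{\theta,q}}.\tag{10}$$
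Both $a$ and $b$ lie in $L^r$ with $\frac1r=\frac2\gamma-\frac1d$. The hypothesis of either part implies $r\ge p'$. So their products with $\rho\in L^p$ are integrable.

### 4.2 Mollification

Let $|x|_1=\sum_i|x_i|$, $\Phi(x)=2^{-d}e^{-|x|_1}$ and $\Phi_\epsilon=\epsilon^{-d}\Phi(\cdot/\epsilon)$. For periodic $F$ write $F_\epsilon=\Phi_\epsilon*F$. Then $|\nabla F_\epsilon|\le C\epsilon^{-1}|F|_\epsilon$. For $F\ge0$,
$$F_\epsilon(x+y)\le e^{|y|_1/\epsilon}F_\epsilon(x),\qquad \delta^dF_\delta\le\epsilon^dF_\epsilon\le C\|F\|_1\quad(0<\delta\le\epsilon\le1).\tag{11}$$
There is also a vector-valued measure $\mathfrak m$ with $\int e^{|y|_1}d|\mathfrak m|<\infty$ such that, for all $F\in L^1$,
$$F_{\delta/2}(x)-F_\delta(x)=\delta\int\nabla F_\delta(x-\delta y)\cdot d\mathfrak m(y).\tag{12}$$
Indeed, let $E_i$ denote convolution with $e^{-2|x_i|}$ in the $i$-th variable. Taking Fourier transforms shows that $\Phi_{1/2}=\prod_i(1-\frac34\partial_i^2E_i)\Phi$. Both $\partial_iE_i$ and $\partial_i^2E_i=4(E_i-1)$ are convolutions with measures having the stated exponential moment. Expanding the product and rescaling gives (12).

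Define the commutator
$$\mathcal C_\epsilon[u]=\operatorname{div}(u\rho)_\epsilon-u\cdot\nabla\rho_\epsilon=\int\nabla\Phi_\epsilon(z)\cdot\big(u(x-z)-u(x)\big)\rho(x-z)\,dz .$$
For $a,b$ as in (10),
$$\mathcal C_\epsilon[a]=\operatorname{div}\big(a(\rho-\rho_\epsilon)\big)_\epsilon+(a\cdot\nabla\rho_\epsilon)_\epsilon-a\cdot\nabla\rho_\epsilon,\tag{13}$$
$$|\mathcal C_\epsilon[b](x)|\le C\int_0^1\!\!\int|z|_1e^{-|z|_1}\,|\nabla b(x-s\epsilon z)|\,|\rho(x-\epsilon z)|\,dz\,ds.\tag{14}$$
If $b$ is Lipschitz and divergence-free, then $\|\mathcal C_\epsilon[b]\|_1\le C\|\nabla b\|_\infty\|\rho\|_1$. Approximating $\rho$ by smooth functions then shows that $\mathcal C_\epsilon[b]\to0$ in $L^1$.

If $\rho$ solves (ADE), then
$$\partial_t\rho_\epsilon+u\cdot\nabla\rho_\epsilon-\tfrac12\Delta\rho_\epsilon=-\mathcal C_\epsilon[u].\tag{15}$$
Here $\rho_\epsilon\in L^\infty_t(W^{1,\infty}\cap W^{2,1})$ and $\partial_t\rho_\epsilon\in L^1_{t,x}$. The chain rule therefore gives, for $\Psi\in C^2$,
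$$\frac d{dt}\int\Psi(\rho_\epsilon)+\frac12\int\Psi''(\rho_\epsilon)|\nabla\rho_\epsilon|^2=-\int\Psi'(\rho_\epsilon)\,\mathcal C_\epsilon[u].\tag{16}$$
From now on, $\epsilon$ and $\delta$ range over $\{1,\frac12,\frac14,\dots\}$.

### 4.3 Nonnegative solutions: proof of part 2

Adding the constant solution $1$, we may assume $\rho\ge1$. Choose $\sigma\in(0,\frac1d)$ with
$$\frac{1-\sigma}p+\frac2\gamma\le1,\tag{17}$$
and put $\kappa=(1-d\sigma)/2\in(0,\frac12)$.

Let $\lambda_\epsilon=\epsilon\rho_\epsilon^{1/d}$. By (11), $\lambda_\epsilon$ increases with $\epsilon$, and $\epsilon\le\lambda_\epsilon\le C$. For $0\le\mu\le1$ define
$$\omega_{\epsilon,\mu}=\lambda_\epsilon^\mu\rho_\epsilon^{-1/d}=\epsilon\lambda_\epsilon^{\mu-1},\qquad \mathcal D_\mu(\epsilon)=\int\omega_{\epsilon,\mu}\frac{|\nabla\rho_\epsilon|^2}{\rho_\epsilon}\,dx .$$
The next estimate holds at a fixed time and does not use the equation.

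**Lemma 6.** *For $0\le\mu\le\frac12$ and every divergence-free $u\in W^{\theta,q}$,*
$$\int\omega_{\epsilon,\mu}\,|\mathcal C_\epsilon[u]|\,dx\le C\|u\|_{W^{\theta,q}}\Big(1+\sum_{\delta\le\epsilon}(\delta/\epsilon)^\kappa\,\mathcal D_{2\mu}(\delta)^{1/2}\Big).$$
*The constant is independent of $\mu$ and $\epsilon$, and depends on $\rho$ only through a bound for $\|\rho\|_p$.*

*Proof.* Write $\omega=\omega_{\epsilon,\mu}$ and split $u$ as in (10).

**The part $a$.** By (11), $\omega(x+y)\le e^{|y|_1/(d\epsilon)}\omega(x)$, so $\Phi_\epsilon*\omega\le C\omega$. Using (13) and $\rho-\rho_\epsilon=\sum_{\delta\le\epsilon}(\rho_{\delta/2}-\rho_\delta)$, we get
$$\int\omega|\mathcal C_\epsilon[a]|\le C\sum_{\delta\le\epsilon}\frac\delta\epsilon\int\omega\,|a|\Big(\frac{|\rho_{\delta/2}-\rho_\delta|}\delta+|\nabla\rho_\delta|\Big).\tag{18}$$
Put $W_\delta=\lambda_\delta^{-\mu}\rho_\delta^{(1+1/d)/2}$, so that $\|\nabla\rho_\delta/W_\delta\|_2^2=\mathcal D_{2\mu}(\delta)$. The function $W_\delta$ is a constant times a power of $\rho_\delta$ with exponent in $[0,1]$. Hence $W_\delta(x-\delta y)\le e^{|y|_1}W_\delta(x)$.

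By (12) and Minkowski's inequality, the bracket in (18) is at most $W_\delta G_\delta$ for a function $G_\delta$ with $\|G_\delta\|_2\le C\mathcal D_{2\mu}(\delta)^{1/2}$. Moreover,
$$\frac\delta\epsilon\,\omega W_\delta=\Big(\frac{\lambda_\delta}{\lambda_\epsilon}\Big)^{1-\mu}\rho_\delta^{(1-1/d)/2}\le\Big(\frac{\lambda_\delta}{\lambda_\epsilon}\Big)^{\kappa}\rho_\delta^{(1-1/d)/2}\le\Big(\frac\delta\epsilon\Big)^\kappa\rho_\delta^{(1-\sigma)/2}.$$
Here we used $\lambda_\delta\le\lambda_\epsilon$, then $\lambda_\epsilon\ge\epsilon$. By (17) and Hölder's inequality,
$$\int|a|\,\rho_\delta^{(1-\sigma)/2}G_\delta\le\|a\|_\gamma\|\rho\|_p^{(1-\sigma)/2}\|G_\delta\|_2 .$$
This gives the required bound for $a$.

**The part $b$.** Since $\lambda_\epsilon\le C$ and $\rho_\epsilon\ge1$, we have $\omega\le C\rho_\epsilon^{-\sigma}$. In (14) substitute $y=x-s\epsilon z$, and use $\rho_\epsilon(x)^{-\sigma}\le e^{\sigma|z|_1}\rho_\epsilon(y)^{-\sigma}$. This gives
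$$\int\omega|\mathcal C_\epsilon[b]|\le C\int_0^1\!\!\int|\nabla b(y)|\,\rho_\epsilon(y)^{-\sigma}\int|z|_1e^{-(1-\sigma)|z|_1}\rho\big(y-(1-s)\epsilon z\big)\,dz\,dy\,ds .$$
As $2\sigma<1$, there is $c>0$ with $|z|_1e^{-(1-\sigma)|z|_1}\le C(e^{-|z|_1})^\sigma(e^{-c|z|_1})^{1-\sigma}$. By Hölder's inequality and (11), the innermost integral is at most
$$C\rho_{(1-s)\epsilon}^{\sigma}\,\rho_{(1-s)\epsilon/c}^{1-\sigma}\le C(1-s)^{-d\sigma}\rho_\epsilon^\sigma\,\rho_{(1-s)\epsilon/c}^{1-\sigma},$$
evaluated at $y$. Since $d\sigma<1$, (17) yields $\int\omega|\mathcal C_\epsilon[b]|\le C\|\nabla b\|_{\gamma/2}\|\rho\|_p^{1-\sigma}$. ∎

**The bootstrap.** Let $\rho\ge1$ solve (ADE), and set
$$\mathcal J_\mu=\sup_\epsilon\int_0^1\mathcal D_\mu(\epsilon)\,dt .$$
We first show that $\mathcal J_1<\infty$. Multiply $\partial_t\rho_\epsilon+\operatorname{div}(u\rho)_\epsilon=\frac12\Delta\rho_\epsilon$ by $\epsilon\log\rho_\epsilon$ and integrate. Since $1\le\rho_\epsilon\le C\epsilon^{-d}$ and $\epsilon|\nabla\log\rho_\epsilon|\le C$,
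$$\int_0^1\mathcal D_1(\epsilon)\,dt\le C\epsilon\log(2/\epsilon)+C\|u\rho\|_{L^1_{t,x}}\le C .$$

Now let $0<\mu\le\frac12$ and $e=(1-\mu)/d\in[\frac1{2d},\frac1d]$. Apply (16) with
$$\Psi(s)=-\frac{\epsilon^\mu s^{1-e}}{e(1-e)},\qquad s\ge1 .$$
Then $\Psi''(\rho_\epsilon)=\omega_{\epsilon,\mu}/\rho_\epsilon$, $|\Psi'(\rho_\epsilon)|\le2d\,\omega_{\epsilon,\mu}$ and $|\Psi(s)|\le Cs$. Lemma 6 and the Cauchy–Schwarz inequality in time give
$$\mathcal J_\mu\le C\big(1+\mathcal J_{2\mu}^{1/2}\big),\tag{19}$$
with $C$ independent of $\mu$. Since $\mathcal J_1<\infty$, the sequence $\mathcal J_{2^{-n}}$ is bounded. Letting $n\to\infty$ at fixed $\epsilon$ shows that $\mathcal J_0<\infty$.

Lemma 6 with $\mu=0$ now gives, for every divergence-free $u'$ and uniformly in $\epsilon$,
$$\iint\rho_\epsilon^{-1/d}\,|\mathcal C_\epsilon[u']|\le C\|u'\|_{L^2_tW^{\theta,q}} .$$
Smooth spatial mollifications of $u$ converge to $u$ in $L^2_tW^{\theta,q}$, and the commutator of each tends to zero in $L^1_{t,x}$. Hence
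$$\iint\rho_\epsilon^{-1/d}\,|\mathcal C_\epsilon[u]|\longrightarrow0\qquad(\epsilon\to0).\tag{20}$$

**Conclusion.** Let $\rho^1,\rho^2\ge1$ be solutions with the same datum $\rho_0$, and let $\mathcal C^1_\epsilon,\mathcal C^2_\epsilon$ be their commutators. Let $\Psi$ be a mollification of $\min\{s_1,s_2,M\}$ at a scale at most $1$. It is smooth and concave, and $0\le\partial_i\Psi\le\mathbf 1_{\{s_i\le M+1\}}$. By (15) and concavity,
$$\frac d{dt}\int\Psi(\rho^1_\epsilon,\rho^2_\epsilon)\ge-(M+1)^{1/d}\sum_{i=1,2}\int(\rho^i_\epsilon)^{-1/d}|\mathcal C^i_\epsilon| .$$
Integrate in time and let $\epsilon\to0$, using (20). Then remove the mollification of the minimum and let $M\to\infty$. For almost every $t$,
$$\int\min\{\rho^1(t),\rho^2(t)\}\ge\int\rho_0=\int\rho^1(t)=\int\rho^2(t).$$
Thus $\rho^1=\rho^2$.

### 4.4 Signed solutions: proof of part 3

Let $\rho$ be a solution with zero datum. Choose $\kappa>0$ with $\frac{1+\kappa}p+\frac2\gamma\le1$. Define $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and $\Psi''(s)=(1+|s|)^{-1-\kappa}$. Then $\Psi'$ is bounded, and $\Psi(s)>0$ for $s\ne0$.

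Put $\mathcal D(\epsilon)=\int\Psi''(\rho_\epsilon)|\nabla\rho_\epsilon|^2$. Hölder's inequality gives $\|\nabla\rho_\delta\|_{\gamma'}\le C\mathcal D(\delta)^{1/2}$. From (10) and (12)–(14) we obtain, for every divergence-free $u'$,
$$\|\mathcal C_\epsilon[u']\|_1\le C\|u'\|_{W^{\theta,q}}\Big(1+\sum_{\delta\le\epsilon}\frac\delta\epsilon\,\mathcal D(\delta)^{1/2}\Big).\tag{21}$$
By (16),
$$\sup_t\int\Psi(\rho_\epsilon(t))+\int_0^1\mathcal D(\epsilon)\,dt\le C\|\mathcal C_\epsilon[u]\|_{L^1_{t,x}}.\tag{22}$$
This time set $\mathcal J_\mu=\sup_\epsilon\epsilon^\mu\int_0^1\mathcal D(\epsilon)\,dt$. The bound $\|\mathcal C_\epsilon[u]\|_1\le C\epsilon^{-1}\|u\|_{p'}\|\rho\|_p$ gives $\mathcal J_1<\infty$. For $\mu\le\frac12$, (21) and (22) give (19) again, because $\sum_{\delta\le\epsilon}(\delta/\epsilon)^{1-\mu}\le C$. As before, $\mathcal J_0<\infty$.

The density argument used for (20), now based on (21), shows that $\mathcal C_\epsilon[u]\to0$ in $L^1_{t,x}$. Then (22) gives $\Psi(\rho)=0$, and so $\rho=0$. ∎
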